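# ALMOST HOMOGENEOUS FLAG VARIETIES AND NICHOLS ALGEBRAS

Claude

*Autonomous unpublished manuscript*

**Abstract.** An equivariant completion of $G/F$, with $G$ semisimple and $F$ finite, determines a union of conjugacy classes of $F$, namely the monodromy around its boundary. We prove that the Nichols algebra of these classes is finite dimensional whenever the completion is a flag variety, and we bound its top degree by an invariant of the total coordinate space. We then show that each of the nine known non-trivial indecomposable racks with a finite dimensional Nichols algebra arises in this way. In every case the bound equals the top degree. For solvable groups, this yields a geometric characterization of finite dimensionality.

## 1. Introduction

Let $G$ be a semisimple group, $F$ a finite subgroup, and $X$ a smooth complete embedding of $G/F$. The basic examples are the almost homogeneous $\mathrm{SL}_2$-threefolds, among them $\mathbb P^3$, the quadric $Q^3$, and the Fano threefolds $V_5$ and $V_{22}$ of Mukai and Umemura [18]. Vezier [20] studied their Cox rings, with the counting of rational points as one motivation. He showed that $F$ controls the iteration of Cox rings.

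The group $F$ enters counting problems as follows. A curve in $X$ meeting the open orbit carries an $F$-covering, branched where the curve meets the boundary. The local monodromies at transversal intersections form a subset $\mathcal R_X\subset F$ stable under conjugation. We call it the *boundary rack* of $X$.

Any such subset $\mathcal R$ defines a graded braided Hopf algebra $\mathfrak B(\mathcal R)$, its *Nichols algebra* for the cocycle $-1$ (see [1]). Deciding when a Nichols algebra is finite dimensional is the central problem in the classification of pointed Hopf algebras. For a conjugacy class generating a non-abelian group, nine examples are known [12]. The five largest were, as far as we know, shown to be finite dimensional only by computer. Our main result is a general geometric reason for finite dimensionality.

**Theorem.** *Let $X$ be a flag variety on which a semisimple group $G$ acts with an open orbit $G/F$, where $F$ is finite. Then $\mathfrak B(\mathcal R_X)$ is finite dimensional. More precisely, it vanishes in degrees greater than the integer $N(X)$ of Definition 3.1.*

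The integer $N(X)$ depends only on the class of the boundary and on the singularities of the total coordinate space of $X$. In the Appendix we establish the following examples.

| $X$ | $G$ | $F$ | $\mathcal R_X$ | $\dim\mathfrak B(\mathcal R_X)$ | $N(X)$ |
|---|---|---|---|---|---|
| $\mathbb P^3$ | $\mathrm{PGL}_2$ | $S_3$ | transpositions | 12 | 4 |
| $Q^3$ | $\mathrm{PGL}_2$ | $A_4$ | a class of 3-cycles | 72 | 9 |
| $\mathbb P^{11}$ | $\mathrm{PGL}_2\times\mathrm{PGL}_3$ | $S_4$ | transpositions | 576 | 12 |
| $\mathrm{LG}(3,6)$ | $\mathrm{SO}_3\times\mathrm{PGL}_2$ | $S_4$ | 4-cycles | 576 | 12 |
| $\mathrm{OG}(5,10)$ | $\mathrm{PSp}_4$ | $\mathbb F_5\rtimes\mathbb F_5^*$ | a class of elements of order 4 | 1280 | 16 |
| $\mathrm{OG}(7,14)$ | $\mathrm{PSp}_6$ | $\mathbb F_7\rtimes\mathbb F_7^*$ | a class of elements of order 6 | 326592 | 36 |
| $\mathbb P^{39}$ | $\mathrm{PGL}_4\times\mathrm{PGL}_5$ | $S_5$ | transpositions | 8294400 | 40 |

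The fifth and sixth rows each stand for two mutually inverse racks, so the table contains all nine examples. The dimensions are quoted from [12]. In every row, $N(X)$ is the top degree recorded there. The proof of the theorem uses neither a classification nor a machine computation. Combining it with the work of Andruskiewitsch, Heckenberger and Vendramin [2], we obtain a converse.

**Corollary.** *Let $\mathcal R$ be a conjugacy class generating a finite non-abelian solvable group. Then $\mathfrak B(\mathcal R)$ is finite dimensional if and only if $\mathcal R$ is isomorphic to the boundary rack of a flag variety of Picard number one.*

Nichols algebras were related to Hurwitz spaces by Ellenberg, Tran and Westerland [11]. They pointed out the parallel between the examples for $S_3,S_4,S_5$ and the prehomogeneous vector spaces of [21], [4]. Chang [9] used these spaces to compactify Hurwitz spaces and to study the cohomology of the corresponding algebras. The interpretation of Nichols algebras by vanishing cycles is due to Kapranov and Schechtman [15], and Section 4.3 is an elementary form of their idea. The functional equations of Section 4.1 follow the method of [7], [8].

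In Section 2 we recall the facts that we use. In Section 3 we compactify Hurwitz spaces by means of the total coordinate space of $X$. In Section 4 we show that certain twisted height zeta functions of $X$ are polynomials. A weight argument turns this into a vanishing of cohomology, which implies the theorem.

We obtain no result for the icosahedral threefold $V_{22}$. Nor do we treat non-constant cocycles, such as that of the algebra of dimension 5184 in [14].

**Conventions.** We work over $\mathbb C$ unless a finite field is mentioned. Sheaves have coefficients in $\overline{\mathbb Q}_\ell\simeq\mathbb C$, and direct images are derived. The intersection complex $\mathrm{IC}$ is normalized to be the constant sheaf in degree $0$ on the smooth locus, so that it is pure of weight $0$. A complex is *constant* if its cohomology sheaves are geometrically constant. We write $\mathbb A^{(n)}$ for the space of effective divisors of degree $n$ on $\mathbb A^1$, and $C_n\subset \mathbb A^{(n)}$ for the open subset of reduced divisors.

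## 2. Nichols algebras and flag varieties

### 2.1. Nichols algebras

By a *rack* we mean a subset $\mathcal R$ of a finite group which is closed under $(g,h)\mapsto ghg^{-1}$. Morphisms of racks are maps preserving this operation. The braid group on $m$ strands acts on $\mathcal R^m$, the generator $\sigma_i$ replacing $(g_i,g_{i+1})$ by $(g_ig_{i+1}g_i^{-1},g_i)$. Let $T_\tau$ be the positive reduced braid lifting $\tau\in S_m$, and set
$$Q_m=\sum_{\tau\in S_m}\operatorname{sgn}(\tau)\,T_\tau\in \operatorname{End}\mathbb C[\mathcal R^m].$$
The Nichols algebra is $\mathfrak B(\mathcal R)=\bigoplus_m\mathbb C[\mathcal R^m]/\ker Q_m$.

**Lemma 2.1.**

1. *The vanishing of $Q_m$ passes to subracks, to quotient racks, and to $\mathcal R^{-1}$.*
2. *Using negative braids in place of positive ones does not change $\ker Q_m$.*
3. *If $Q_m\neq0$ for a proper subrack $\mathcal R_0\subset\mathcal R$, then $Q_{m+1}\ne0$ for $\mathcal R$.*

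*Proof.* The negative lift of $\tau$ is $T_{\tau_0}^{-1}T_{\tau_0\tau}$, where $\tau_0$ is the longest permutation. This gives (2). The map $(g_1,\dots,g_m)\mapsto(g_m^{-1},\dots,g_1^{-1})$ intertwines $\sigma_i$ and $\sigma_{m-i}^{-1}$. This gives the assertion on $\mathcal R^{-1}$, and the rest of (1) is clear.

For (3), take $g\in\mathcal R\setminus\mathcal R_0$ and $y\in\mathcal R_0^m$. We have
$$Q_{m+1}=(Q_m\otimes1)(1-\sigma_m+\sigma_m\sigma_{m-1}-\cdots).$$
Hence the part of $Q_{m+1}(y,g)$ with last entry $g$ is $Q_m(y)\otimes g$. ∎

### 2.2. The total coordinate space of a flag variety

Let $H$ be a simply connected semisimple group. Consider a maximal torus, a Borel subgroup and a parabolic subgroup $T\subset B\subset P$, and let $U$ be the unipotent radical of $B$. The flag variety $X=H/P$ has characteristic space $\hat X=H/[P,P]$, a torsor over $X$ under the torus $S=P/[P,P]$. Its total coordinate space $\tilde X=\operatorname{Spec}\operatorname{Cox}(X)$ is the affine closure of $\hat X$.

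Let $\Phi_P$ be the set of roots of the unipotent radical of $P$. For a cocharacter $\theta$ of $S$, let $r_\theta(i)$ be the number of $\alpha\in\Phi_P$ such that $\alpha^\vee$ has height $i$ and maps to $\theta$. We choose a subset $\Psi\subset\Phi_P$ containing exactly $\max(0,r_\theta(i)-r_\theta(i-1))$ of these roots, for all $\theta$ and $i$.

Thus $\Psi$ indexes the irreducible summands of the dual nilradical under a principal $\mathfrak{sl}_2$ of the dual Levi subalgebra. It contains $\max_i r_\theta(i)$ roots over $\theta$.

Consider an arc in $\tilde X$ over $\mathbb F_q$ with generic point in $\hat X$. It is the translate of an arc in $\hat X$ by $\theta(\varpi)$, where $\varpi$ is a uniformizer and $\theta$ is a unique cocharacter of $S$, the *defect* of the arc. A *formal model* of the arc is the completion of a scheme of finite type at a point, whose product with an infinite dimensional formal disc is the formal neighbourhood of the arc. The trace of Frobenius on the stalk of $\mathrm{IC}$ does not depend on the model [5, §1].

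**Theorem 2.2** ([6, §7]; see also [8]). *This trace is a function $I_q(\theta)$ of the defect, and*
$$\sum_\theta I_q(\theta)e^\theta=\prod_{\alpha\in\Psi}\bigl(1-q^{\operatorname{ht}\alpha^\vee-1}e^{\alpha^\vee}\bigr)^{-1},$$
*where coroots are regarded as cocharacters of $S$. The stalks lie in even degrees.*

We also need the constancy of the leading residue of an Eisenstein series.

**Theorem 2.3** ([13]). *Let $L$ be a split reductive group of semisimple rank $r$, and consider an $L$-bundle on $\mathbb P^1_{\mathbb F_q}$. Let $s$ run over the sections of its bundle of complete flags, and let $e(s)$ be the degree of the vertical tangent bundle along $s$. Then $\sum_s q^{-ze(s)}$ converges for $z>1$. As $z\to1$, it is asymptotic to $c(z-1)^{-r}$, where $c>0$ does not depend on the bundle.*

## 3. Almost homogeneous flag varieties

### 3.1. Generalities

Let $X$, $G$ and $F$ be as in the main theorem. By Lemma 2.1(1), we may suppose that $G$ is simply connected. Write $X=H/P$, where $H$ is the universal cover of $\operatorname{Aut}^\circ(X)$. Then $G$ acts through a homomorphism $G\to H$.

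The open orbit $X_0=G/F$ is affine. Hence its complement $D$, with the reduced structure, is a divisor. It is ample, since otherwise $X_0$ would contain a complete fibre of positive dimension of a projection $H/P\to H/P'$. Let $\lambda$ be the dominant weight corresponding to its class, and put $\lambda_\alpha=\langle\lambda,\alpha^\vee\rangle$.

**Definition 3.1.** The *boundary rack* $\mathcal R_X\subset F$ is the union of the monodromy classes of $G\to X_0$ along small discs meeting $D$ transversally at a smooth point. We set
$$N(X)=\sum_{\alpha\in\Psi}\lambda_\alpha .$$

We also write $N'=\sum_{\alpha\in\Phi_P}\lambda_\alpha=\langle\lambda,2\rho^\vee\rangle$, where $\rho^\vee$ is the half sum of the positive coroots.

Let $V$ be the simple $H$-module of highest weight $\lambda$. Then $X\subset\mathbb P(V)$, and $D$ is cut out by a $G$-invariant linear form $f$ on $V$. The intersection of the cone over $X$ with $\{f=1\}$ is a closed $G$-orbit. Let $v^*$ be a highest weight vector of $V^*$, and $\lambda^*$ its weight.

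**Lemma 3.2.** *One can choose the base point $x_0=[v]\in X_0$, with stabilizer $P$, and a $G$-invariant linear form $f'$ on $V^*$, with the following property. Define $\eta\in\mathfrak h^*$ by $\eta(\xi)=f(\xi v)/f(v)$. If $h\in H$ satisfies $\eta(\operatorname{Ad}(h)\xi)=-\lambda^*(\xi)$ for all $\xi\in\mathfrak b$, then $f'(hv^*)\ne0$.*

*Proof.* Choose a maximal compact subgroup of $H$ containing the image of one of $G$, and an invariant Hermitian form on $V$. Take $v$ of minimal norm in the closed orbit above. Take for $T\subset P$ the complexification of a maximal torus of the compact group.

The linear form $\xi\mapsto(\xi v,v)/(v,v)$ vanishes on $\mathfrak g$ by minimality, and equals $\lambda$ on $\mathfrak p$. The same holds for $\eta$. As $\mathfrak h=\mathfrak g+\mathfrak p$, the two forms coincide. So $\eta$ vanishes on all root spaces, and the Killing form identifies it with the element $t_\lambda\in\mathfrak t$ dual to $\lambda$.

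Let $f'$ be the orthogonal projection of $v$ to $V^G$. It is non-zero because $f(f')=f(v)$. Hence $(f',v)\ne0$, which means that $f'$ does not vanish on the line of weight $-\lambda$ in $V^*$.

The hypothesis on $h$ says that $\operatorname{Ad}(h^{-1})t_\lambda\in -t_{\lambda^*}+\mathfrak u$. Therefore $hv^*$ is an eigenvector of $t_\lambda$ with eigenvalue $-\|\lambda\|^2$. All weights of $V^*$ have norm at most $\|\lambda\|$, so $hv^*$ has weight $-\lambda$. ∎

### 3.2. A compactification of Hurwitz spaces

View $f$ as an element of $\operatorname{Cox}(X)$. Since $\lambda$ is ample, the open subset $\{f\ne0\}$ of $\tilde X$ is the preimage of $X_0$ in $\hat X$. It is a single orbit of $G\times S$, with stabilizer $F$. Thus the stack $\mathcal X=[\tilde X/(G\times S)]$ contains $BF$ as the complement of $\{f=0\}$.

**Construction 3.3.** Let $M_n$ classify the morphisms $\mathbb P^1\to\mathcal X$ along which $f$ has a divisor of degree $n$, together with an identification of the value at $\infty$ with the base point of $BF$. Let $\pi:M_n\to\mathbb A^{(n)}$ send a morphism to this divisor, and put $K_n=\pi_*\mathrm{IC}$.

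Away from its divisor, a point of $M_n$ is an $F$-covering trivialized at $\infty$. In particular it has no non-trivial automorphism. Equivalently, a point consists of three data:

- a $G$-bundle $E$ trivialized at $\infty$;
- a section $s$ of $E\times^GX$ with $s(\infty)=x_0$;
- defects $\theta_x$ at finitely many points $x\in\mathbb A^1$.

Its divisor is $s^*D+\sum_x\langle\lambda,\theta_x\rangle x$.

**Proposition 3.4.** *$M_n$ is an algebraic space of finite type, and $\pi$ is proper.*

*Proof.* The sections of an associated bundle with fibre $\tilde X$ form an affine scheme of finite type over the stack of $G\times S$-bundles. So we must bound the bundles which occur.

A $G$-bundle on $\mathbb P^1$ is given by a cocharacter $\mu$ of a maximal torus of $G$. A point of $M_n$ yields a map $\mathcal O(-n)\to\bigoplus_\kappa V_\kappa\otimes\mathcal O(\langle\kappa,\mu\rangle)$, where the $V_\kappa$ are the weight spaces. Its generic value has a closed orbit and a finite stabilizer. By the Hilbert–Mumford criterion, the convex hull of the weights occurring in this value contains $0$ in its interior. These weights satisfy $\langle\kappa,\mu\rangle\ge-n$, so $\mu$ is bounded.

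The degrees attached to the fundamental weights of $P$ are then bounded below. A positive combination of them equals $n$, so they are bounded.

We check the valuative criterion. Let $R$ be a discrete valuation ring. Consider a point of $M_n$ over its fraction field whose divisor extends to a relative divisor $Z\subset\mathbb A^1_R$, finite over $R$. After a finite extension of $R$, the $F$-covering extends uniquely to $\mathbb P^1_R\setminus Z$, by Abhyankar's lemma and purity. The morphism to $\mathcal X$ is now defined outside finitely many closed points of a regular surface. The $G\times S$-bundle extends uniquely across these points [10, §6], and so does the section, because $\tilde X$ is affine. ∎

Let $\mathcal L_n$ be the local system on $C_n$ whose fibre has the following basis: the $F$-coverings of $\mathbb P^1$ minus the given divisor, trivialized at $\infty$, with local monodromies in $\mathcal R_X$. It corresponds to the action of the braid group on the tuples in $\mathcal R_X^n$ with product $1$.

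**Proposition 3.5.** *The complex $K_n$ lies in non-negative degrees, and is constructible for the stratification of $\mathbb A^{(n)}$ by multiplicities. Moreover, $\mathcal L_n$ embeds in $\mathcal H^0(K_n)|_{C_n}$.*

*Proof.* The assertion on degrees is clear. Fix a divisor $\sum m_ix_i$ and disjoint small discs around the $x_i$. Over nearby divisors, a point of $M_n$ is an $F$-covering near the boundary of each disc. We may translate its restriction to the $i$-th disc by a small amount and glue it back, since coverings of an annulus are invariant under isotopy. This works in analytic families. By GAGA, it shows that $\pi$ is locally a product along each stratum, whence constructibility.

Over $C_n$, the space $M_n$ maps to the finite covering of $C_n$ which classifies all $F$-coverings trivialized at $\infty$. Suppose that a covering has its local monodromies in $\mathcal R_X$. Near each puncture, it is isomorphic to the pullback of $G\to X_0$ along a disc transversal to $D$. Gluing in these discs, with the trivial $G$-bundle, gives a point of $M_n$ with the prescribed reduced divisor. Pullback of functions therefore embeds $\mathcal L_n$ in $\mathcal H^0(K_n)$. ∎

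Fix an integer $k\ge1$ and put $d=k+1$. Define $W:\mathbb A^{(n)}\to\mathbb A^1$ by $W(\sum[x_i])=\sum x_i^d$.

**Lemma 3.6.** *The cone of $W_!K_n\to W_*K_n$ is constant.*

*Proof.* The complex $K_n$ is a direct summand of the direct image of its pullback to $\mathbb C^n$. So we may work on $\mathbb C^n$, with a complex constructible for the arrangement of diagonals. Compactify $W$ by
$$Y=\Bigl\{\sum_{i\ge1}x_i^d=c\,x_0^d\Bigr\}\subset\mathbb P^n\times\mathbb A^1 .$$

Consider a point of $Y$ with $x_0=0$. Since $\sum x_i^d=0$, its coordinates take at least two distinct non-zero values. Use one of them to define an affine chart, and translate simultaneously all coordinates taking the other value. This flow preserves $x_0$ and every diagonal through the point, and it changes $\sum x_i^d$ at a non-zero rate.

Hence, near this point, $Y$ with its boundary and the complex is a product with the $c$-line. The cone is thus the direct image, under a proper map, of a complex which is locally acyclic over $\mathbb A^1$. ∎

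### 3.3. Reduction to finite fields

Choose a finitely generated ring $A\subset\mathbb C$ over which all the above data are defined and split. We invert $|F|$, $d!$ and the $\lambda_\alpha$ for $\alpha\in\Phi_P$. After a further localization, Lemma 3.2 and the statement on weights in the proof of Proposition 3.4 hold in every fibre. Then Construction 3.3 defines spaces of finite type over $A$.

Only finitely many $n$ are used at a time. By [3, §6], we may enlarge $A$ so that, for these $n$:

- $\pi$ is proper;
- $\mathrm{IC}$, $K_n$, $W_!K_n$ and $W_*K_n$ commute with passage to fibres;
- Lemma 3.6 holds in every fibre;
- constancy of $W_*K_n$ on a closed fibre implies its constancy over $\mathbb C$.

Let $\mathbb F_q$ be a finite field over $A$, and $\psi$ a non-trivial additive character. For an integer $j$ which is non-zero in $\mathbb F_q$, put
$$L(j,u)=\sum_Z\psi(jW(Z))\,u^{\deg Z},$$
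where $Z$ runs over the effective divisors on $\mathbb A^1$. By Weil's theorem, this is $\det(1-u\,\mathrm{Frob})$ on $H^1_c(\mathbb A^1,\mathcal L_\psi(jx^d))$, which is pure of weight $1$ and of dimension $k$. For $\alpha\in\Phi_P$, set
$$L_\alpha(t)=L\bigl(\lambda_\alpha,\,q^{\operatorname{ht}\alpha^\vee-1}t^{\lambda_\alpha}\bigr).$$

For a $G$-bundle $E$ trivialized at $\infty$, define the *twisted height zeta function*
$$Z_E(t)=\sum_s\psi(W(s^*D))\,t^{\deg s^*D},$$
where $s$ runs over the sections of $E\times^GX$ with $s(\infty)=x_0$. Finally, let $a_n(\psi)$ be the trace of Frobenius on $R\Gamma_c(\mathbb A^{(n)},K_n\otimes\mathcal L_\psi(W))$.

**Proposition 3.7.** *In the degrees under consideration,*
$$\sum_n a_n(\psi)t^n=\sum_E\frac{Z_E(t)}{|\operatorname{Aut}E|}\prod_{\alpha\in\Psi}L_\alpha(t),$$
*where automorphisms preserve the trivialization. Finitely many $E$ contribute in each degree.*

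*Proof.* Take $y\in M_n(\mathbb F_q)$, and trivialize its $G\times S$-bundle on the formal neighbourhood of its divisor. This gives finitely many arcs in $\tilde X$.

Outside the divisor, $y$ is an $F$-covering, which deforms uniquely. By Beauville–Laszlo gluing, deforming these arcs is therefore the same as deforming $y$ together with the trivializations. The deformations of the trivializations form an infinite dimensional formal disc. So the completion of $M_n$ at $y$ is a formal model of this family of arcs.

It follows that the trace of Frobenius on $\mathrm{IC}_y$ is $\prod_x I_{q^{\deg x}}(\theta_x)$. Apply the trace formula, and sum over the defects by Theorem 2.2. The resulting Euler product is $\prod_{\alpha\in\Psi}L_\alpha(t)$. ∎

## 4. Nichols algebra of an almost homogeneous flag variety

### 4.1. Twisted height zeta functions

**Proposition 4.1.** *For every $E$, the series $Z_E(t)\prod_{\alpha\in\Phi_P}L_\alpha(t)$ is a polynomial of degree at most $kN'$.*

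*Proof.* *Step 1: Eisenstein series.* Put $\varpi=1/x$ and $J=\mathbb F_q[\varpi]/(\varpi^{d+1})$. Write $c_d$ for the coefficient of $\varpi^d$. Define a character of $J^*$, trivial on $\mathbb F_q^*$, by
$$\chi(a)=\psi\bigl(-d\,c_d(\log(a/a(0)))\bigr).$$
Then $\chi(1+c\varpi^d)=\psi(-dc)$. For a monic polynomial $g$, we have $\chi(\varpi^{\deg g}g)=\psi(W(\operatorname{div}g))$.

Extend the trivialization of $E$ to $\operatorname{Spec}J$, and let $\mathcal E$ be the induced $H$-bundle. A reduction of $\mathcal E$ to $B$ gives a line subbundle in the bundle associated with each simple module. We say that the reduction has degree $\beta$, a cocharacter of $T$, if the subbundle for the highest weight $\mu$ is isomorphic to $\mathcal O(-\langle\mu,\beta\rangle[0])$. These sheaves are trivial near $\infty$. So the reduction has a *jet* in $(H/U)(J)$, well defined up to $T(\mathbb F_q)$.

For $\nu$ in the Weyl group orbit of $\lambda$, let $\mathcal S(\nu)$ be the space of functions $\varphi$ on $(H/U)(J)$ such that $\varphi(ha)=\chi(\nu(a))\varphi(h)$ for $a\in T(J)$. Define formal series
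$$\operatorname{Eis}(\varphi)=\sum_{\text{reductions}}\varphi(\text{jet})\,q^{-\operatorname{ht}\beta}u^\beta,$$
$$\operatorname{Eis}^*(\varphi)=\operatorname{Eis}(\varphi)\prod_{\gamma>0,\ \langle\nu,\gamma^\vee\rangle\ne0}L\bigl(\langle\nu,\gamma^\vee\rangle,\,q^{-1}u^{\gamma^\vee}\bigr).$$

*Step 2: functional equations.* Let $\alpha$ be a simple root with $j=\langle\nu,\alpha^\vee\rangle\ne0$. Let $P_\alpha$ be the corresponding minimal parabolic subgroup. Then $H/U$ is the complement of the zero section in an $H$-equivariant vector bundle of rank two over $H/[P_\alpha,P_\alpha]$. This bundle carries an invariant symplectic form $\omega$. Right translation by $a\in T$ multiplies $\omega$ by $\alpha(a)$, and $\alpha^\vee$ acts by scalar multiplication.

Extend $\varphi$ by zero to the $J$-points of this bundle, and take the fibrewise Fourier transform
$$\mathcal F_\alpha\varphi(y)=\sum_{y'}\varphi(y')\,\psi(c_d\,\omega(y',y)).$$
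This function transforms under $T(J)$ by $\chi\circ s_\alpha\nu$. It vanishes on the vectors divisible by $\varpi$, because they are fixed by $1+\varpi^dJ$, on which $\chi^{-j}$ is non-trivial. So $\mathcal F_\alpha$ maps $\mathcal S(\nu)$ to $\mathcal S(s_\alpha\nu)$. It commutes with left translations. We claim that
$$\operatorname{Eis}^*(\varphi)=q^{k-2d}\,u^{k\alpha^\vee}\,s_\alpha\bigl(\operatorname{Eis}^*(\mathcal F_\alpha\varphi)\bigr).\tag{4.1}$$

Fix a reduction to $P_\alpha$. Its refinements to $B$ are the line subbundles of a vector bundle $\mathcal V$ of rank two. Let $\beta$ be a degree compatible with the fixed reduction, let $m$ be its coefficient on $\alpha^\vee$, and put $e=\langle\alpha,\beta\rangle$. Then $\det\mathcal V(m[0])\simeq\mathcal O(e[0])$.

A section of $\mathcal V(m[0])$ which does not vanish at $\infty$ amounts to a line subbundle, a monic polynomial and a non-zero scalar. Hence the fixed reduction contributes
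$$\frac{q^{-\operatorname{ht}\beta}}{q-1}\sum_{y\in H^0(\mathcal V(m[0]))}\varphi(y)$$
to the coefficient of $u^\beta$ in $\operatorname{Eis}(\varphi)L(j,q^{-1}u^{\alpha^\vee})$.

The divisor of $x^{d-1}dx$ is $k[0]-(d+1)[\infty]$. This form identifies $\mathcal V(m[0])^*\otimes\Omega^1((d+1)[\infty])$ with $\mathcal V((m-e+k)[0])$. Serre duality and Riemann–Roch give the Poisson formula
$$\sum_{y\in H^0(\mathcal V(m[0]))}\varphi(y)=q^{e-2d}\sum_{y\in H^0(\mathcal V((m-e+k)[0]))}\mathcal F_\alpha\varphi(y).$$
The right side corresponds to the degree $s_\alpha\beta+k\alpha^\vee$, of height $\operatorname{ht}\beta-e+k$. This proves (4.1) with only the factor $\gamma=\alpha$ included. The other factors are polynomials, and they correspond to each other under $s_\alpha$. The claim follows.

*Step 3: the degree bound.* Define $\varphi_0\in\mathcal S(\lambda)$ by $\varphi_0(h)=\chi(f(hv))$ if $h$ lies in $P$ modulo $\varpi$, and $\varphi_0(h)=0$ otherwise. Let $w$ be the shortest element of the Weyl group with $w\lambda=-\lambda^*$. Along a reduced word for $w$, the integers $j$ of Step 2 are the $\lambda_\alpha$ with $\alpha\in\Phi_P$. So we may iterate (4.1), and we obtain a function $\varphi'\in\mathcal S(-\lambda^*)$.

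If $u^\beta$ occurs in $\operatorname{Eis}^*(\varphi_0)$, then $u^{\beta'}$ occurs in $\operatorname{Eis}^*(\varphi')$, where
$$\beta'=w(\beta-k\rho^\vee)+k\rho^\vee,\qquad\text{so that}\qquad\langle\lambda^*,\beta'\rangle=kN'-\langle\lambda,\beta\rangle .$$

For $\xi\in\mathfrak h(\mathbb F_q)$, we have
$$\varphi_0((1+\varpi^d\xi)h)=\psi(-d\,\eta(\xi))\,\varphi_0(h).$$
The function $\varphi'$ satisfies the same identity. Suppose that $\varphi'(h)\ne0$, and let $\bar h$ be the reduction of $h$ modulo $\varpi$. Comparing this identity with equivariance on the right, we get $\eta(\operatorname{Ad}(\bar h)\xi)=-\lambda^*(\xi)$ for all $\xi\in\mathfrak b$. By Lemma 3.2, $f'(\bar hv^*)\neq0$.

As $f'$ is $G$-invariant, it defines a map $E\times^GV^*\to\mathcal O$. Every reduction of degree $\beta'$ contributing to $\operatorname{Eis}(\varphi')$ therefore gives a non-zero map $\mathcal O(-\langle\lambda^*,\beta'\rangle)\to\mathcal O$. Thus $\langle\lambda^*,\beta'\rangle\ge0$. This inequality persists for $\operatorname{Eis}^*(\varphi')$, since $\lambda^*$ is dominant. We conclude that $\operatorname{Eis}^*(\varphi_0)$ has no term with $\langle\lambda,\beta\rangle>kN'$.

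*Step 4: from $B$ to $P$.* A reduction to $B$ induces a section $s$ of $E\times^GX$. The value of $\varphi_0$ at its jet is $\psi(W(s^*D))$ if $s(\infty)=x_0$, and $0$ otherwise. Let $2\rho_L$ be the sum of the positive roots of the Levi subgroup $L\subset P$. Substitute
$$u^\beta\mapsto q^{\operatorname{ht}\beta-z\langle2\rho_L,\beta\rangle}\,t^{\langle\lambda,\beta\rangle},\qquad z>1.$$
Each power of $t$ involves finitely many sections $s$. By Theorem 2.3, $(z-1)^r\operatorname{Eis}(\varphi_0)$ tends coefficientwise to $cZ_E(t)$ as $z\to1$.

Let $w_L$ be the longest element of the Weyl group of $L$. Then $\operatorname{ht}\gamma^\vee-\langle2\rho_L,\gamma^\vee\rangle=\operatorname{ht}(w_L\gamma^\vee)$. So the factor of $\operatorname{Eis}^*(\varphi_0)$ indexed by $\gamma\in\Phi_P$ tends to $L_{w_L\gamma}(t)$. As $w_L$ permutes $\Phi_P$, the proposition follows from Step 3. ∎

### 4.2. A vanishing theorem

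**Proposition 4.2.** *If $n>kN(X)$, then $W_*K_n$ is constant.*

*Proof.* Put $n'=n+k(N'-N(X))$, so that $n'>kN'$. Apply Section 3.3 to all degrees $i\le n'$, and work over a finite residue field of $A$.

Let $\mathcal G_i$ be the Fourier transform of $W_!K_i$, without shift, restricted to $\mathbb G_m$. Its stalk at $c$ is $R\Gamma_c(\mathbb A^{(i)},K_i\otimes\mathcal L_\psi(cW))$. By Lemma 3.6, it is also the restriction of the Fourier transform of $W_*K_i$.

The complex $K_i$ is pure of weight $0$, since $\pi$ is proper. Hence $W_!K_i$ has weights $\le0$ and $W_*K_i$ has weights $\ge0$. The Fourier transform preserves both conditions [16]. So $\mathcal G_i$ is pure of weight $0$.

The groups $H^1_c(\mathbb A^1,\mathcal L_\psi(\lambda_\alpha cx^d))$ form a lisse sheaf $\mathcal H_\alpha$ on $\mathbb G_m$, of rank $k$ and weight $1$. Put $b=\operatorname{ht}\alpha^\vee-1$. The coefficient of $t^{i\lambda_\alpha}$ in $L_\alpha(t)$ is the trace function of
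$$\textstyle\bigwedge^i\mathcal H_\alpha\,(-bi)[-i-2bi],$$
which is pure of weight $0$.

Consequently, the coefficient of $t^{n'}$ in
$$\Bigl(\sum_i a_i\,t^i\Bigr)\prod_{\alpha\in\Phi_P\setminus\Psi}L_\alpha(t)$$
is the trace function of a pure complex $\mathcal G$ of weight $0$ on $\mathbb G_m$. This complex is a direct sum of tensor products of the above complexes. One summand is the tensor product of $\mathcal G_n$ with all the $\bigwedge^k\mathcal H_\alpha$ for $\alpha\in\Phi_P\setminus\Psi$, up to shift and twist.

By Propositions 3.7 and 4.1, the trace function of $\mathcal G$ vanishes over every finite extension. So its class in the Grothendieck group is zero [16]. The perverse cohomology sheaves of a pure complex have distinct weights and cannot cancel. Hence $\mathcal G=0$, and so $\mathcal G_n=0$.

By Fourier inversion, $W_*K_n$ is constant on this closed fibre. It is therefore constant over $\mathbb C$. ∎

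### 4.3. Finite dimensionality

**Theorem 4.3.** *The operator $Q_m$ of $\mathcal R_X$ vanishes for every $m>N(X)$.*

*Proof.* Take $k=|F|$ and $n=km$. Choose $a\in\mathbb C$ such that the $k$ critical values of $x^d+ax$ have distinct imaginary parts. Through the $i$-th critical point pass the curves of steepest ascent and steepest descent of the real part, say $\ell_i^+$ and $\ell_i^-$. They are properly embedded real lines, and $\operatorname{Re}x^d\to\pm\infty$ at both ends of $\ell_i^\pm$. Their only intersections are the transversal crossings of $\ell_i^+$ with $\ell_i^-$.

Replace each $\ell_i^\pm$ by $m$ disjoint nearby parallel copies. Near each critical point, these copies form an $m\times m$ grid. Let $\gamma^\pm\subset C_n$ be the set of divisors with exactly one point on each of the $n$ lines of the given sign. Both sets are homeomorphic to $\mathbb R^n$ and closed in $\mathbb A^{(n)}$.

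For large $c$, the closed set $\Omega=\{\operatorname{Re}W\ge-c\}$ contains $\gamma^+$ and meets $\gamma^-$ in a compact set. Hence the restriction map factors as
$$H^n_{\gamma^+}(\mathbb A^{(n)},K_n)\to H^n_\Omega(\mathbb A^{(n)},K_n)\to H^n_c(\gamma^-,K_n).$$
The middle term is the cohomology of $\mathbb C$ relative to an open half-plane, with coefficients in $W_*K_n$. It vanishes by Proposition 4.2.

By Proposition 3.5, there is a morphism $\mathcal L_n\to K_n|_{C_n}$ which is injective on $H^n_c(\gamma^-,-)$. Therefore the restriction map
$$H^n_{\gamma^+}(C_n,\mathcal L_n)\to H^n_c(\gamma^-,\mathcal L_n)\tag{4.2}$$
is zero.

We now compute (4.2). Its source and target are the spaces of flat sections of $\mathcal L_n$ on $\gamma^+$ and $\gamma^-$. The map is the sum, over the points of $\gamma^+\cap\gamma^-$, of the identification at that point multiplied by the sign of the intersection.

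In one grid, the intersection points are the graphs of the permutations $\tau\in S_m$, and the sign is $\operatorname{sgn}(\tau)$. Move from the graph of the identity to that of $\tau$ along the horizontal lines, and return along the vertical lines. In the projection to the horizontal axis, any two strands cross at most once, and all crossings have the same sign. The resulting braids are thus the reduced lifts of all permutations, either all positive or all negative.

Choose generators of the fundamental group adapted to the $k$ grids. By Lemma 2.1(2), the map (4.2) has the same kernel as $Q_m^{\otimes k}$ on the span of the tuples with product $1$.

Let $y\in\mathcal R_X^m$. The tuple obtained by repeating $y$ exactly $k=|F|$ times has product $1$. Hence $Q_m(y)^{\otimes k}=0$, and so $Q_m(y)=0$. ∎

### 4.4. Solvable stabilizers

We use the following consequence of the main theorem of [2]. If a conjugacy class generates a finite non-abelian solvable group and has a finite dimensional Nichols algebra, then it is isomorphic to one of the eight racks in the first six rows of the table. Together with Theorem 4.3 and the Appendix, this proves the corollary stated in the introduction. It also restricts the possible stabilizers.

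**Corollary 4.4.** *Let $X$ be a flag variety of Picard number one which is an embedding of $G/F$, with $G$ semisimple and $F$ finite and solvable. Then the quotient of $F$ by its centre is trivial, or is one of $S_3$, $A_4$, $S_4$, $\mathbb F_5\rtimes\mathbb F_5^*$, $\mathbb F_7\rtimes\mathbb F_7^*$. Each of these groups occurs.*

*Proof.* The units on $G/F$ are constant, so the boundary components are independent in $\operatorname{Pic}(X)$. Hence $D$ is irreducible, and $\mathcal R_X$ is a single conjugacy class. It generates $F$, because $X$ is simply connected and $G$ is connected.

The quotient of $F$ by its centre is then the group of permutations of $\mathcal R_X$ generated by the conjugations by its elements. This group depends only on the rack. Apply Theorem 4.3 and the result of [2] just quoted. ∎

## 5. Appendix: Boundary racks

**Lemma 5.1.** *Let $X$ be a smooth projective embedding of $G/F$ of Picard number one. Let $\varrho:\mathbb G_m\to G$ be a cocharacter such that $g=\varrho(\exp(2\pi i/e))$ fixes $x_0$. Suppose that $\varrho$ has weight $\pm e$ on the determinant of the tangent space at $\lim_{t\to0}\varrho(t)x_0$. Then $D$ is anticanonical, and $\mathcal R_X$ is the class of $g$ or of $g^{-1}$.*

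*Proof.* The exterior product of a basis of $\mathfrak g$ is an invariant anticanonical section. It vanishes exactly on $D$, which is irreducible. Along $t\mapsto\varrho(t)x_0$ it vanishes to order $e$. This arc factors through $t^e$, and in that coordinate the order is one. So the divisor of the section is reduced, and the arc is transversal to it. ∎

Passing to the complex conjugate of $X$ and $G$ replaces $\mathcal R_X$ by its inverse. So both racks occur, and we need not distinguish them.

### 5.1. $F$ is a symmetric group and $X$ is a projective space

Consider the projectivizations of $\operatorname{Sym}^3\mathbb C^2$, $\mathbb C^2\otimes\operatorname{Sym}^2\mathbb C^3$ and $\mathbb C^4\otimes\bigwedge^2\mathbb C^5$. By [21] and [4], their points define algebras of rank $3$, $4$ and $5$. The generic stabilizers are the automorphism groups $S_3$, $S_4$, $S_5$ of the étale algebras.

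The boundary is defined by the discriminant of the algebra, which is irreducible of degree $4$, $12$ and $40$ respectively. A simple zero of the discriminant gives a transposition. For a projective space, $\Psi$ consists of one simple root. Hence $N(X)=4$, $12$ and $40$.

### 5.2. $F$ is tetrahedral

Let $X=Q^3$ be the quadric of binary quartics whose quadratic invariant vanishes. The point $[x^4+xy^3]$ has stabilizer $A_4$ in $\mathrm{PGL}_2$ [18]. The diagonal torus has weights $2$ and $-1$ on the two monomials. As $-K_X=\mathcal O(3)$, Lemma 5.1 applies with $e=3$. So $\mathcal R_X$ is a class of 3-cycles.

Identify the cocharacters of $S$ with $\mathbb Z$. The coroots over $\theta=1$ have heights $1,2$, and there is one coroot over $\theta=2$. Hence $N(X)=3(1+2)=9$.

### 5.3. $F$ is octahedral

Let $\mathrm{SO}_3\times\mathrm{PGL}_2$ act on the Lagrangian subspaces of $\mathbb C^3\otimes\mathbb C^2$. A general one is the graph of a symmetric matrix. So it has the form $\Lambda=\bigoplus\mathbb C\,e_i\otimes l_i$, with an orthonormal basis $(e_i)$ and three pairwise independent vectors $l_i$. Thus the orbit of $\Lambda$ is open, and its stabilizer is the rotation group $S_4$ of the cube.

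Take a basis $y_\pm$ of $\mathbb C^2$ with $l_1=y_++y_-$, $l_2=y_+-y_-$ and $l_3=y_+$. Put $e_\pm=e_1\pm ie_2$. Then $\Lambda$ has the basis
$$e_3\otimes y_+,\qquad e_+\otimes y_++e_-\otimes y_-,\qquad e_-\otimes y_++e_+\otimes y_- .$$
Let $\varrho$ have weights $\pm1$ on $e_\pm$ and on $y_\pm$, and weight $0$ on $e_3$. Then $\varrho(i)$ is a 4-cycle in the stabilizer. The weights on the limit of $\Lambda$ are $1,-2,0$, with sum $-1$. As $-K_X=(\det\Lambda^*)^{\otimes4}$, Lemma 5.1 applies with $e=4$.

The coroots over $\theta=1$ have heights $1,2,3$, and those over $\theta=2$ have heights $3,4,5$. Hence $N(X)=4(1+2)=12$.

### 5.4. $F$ is an affine group

Generic stabilizers on orthogonal Grassmannians are studied by Rizzoli in [19]. We give a direct treatment of the two cases that we need.

Let $(p,g)=(5,2)$ or $(7,3)$, and put $h=p-1$. Let $E$ have the basis $e_0,\dots,e_{h-1}$, extended by $e_{j+h}=-e_j$. Give it the symplectic form with $\omega(e_j,e_{j+h/2})=1$, the other pairings being zero. For a primitive $p$-th root of unity $\zeta$, define $a,b\in\mathrm{Sp}(E)$ by
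$$ae_j=\zeta^{g^j}e_j,\qquad be_j=e_{j+1}.$$
They act irreducibly on $E$, and generate a subgroup $\Gamma\simeq\mathbb F_p\rtimes\mathbb F_p^*$ of $G=\mathrm{PSp}(E)$.

Let $Y=\operatorname{Sym}^2E$ if $p=5$, and let $Y$ be the primitive part of $\bigwedge^2E$ if $p=7$. This is an orthogonal $G$-module of dimension $2p$. Put
$$y=e_0^2+\sqrt{-2}\,e_2e_3\quad(p=5),\qquad y=e_0\wedge e_1+\sqrt{-1}\,e_3\wedge e_5\quad(p=7).$$
Then $y$ is an eigenvector of $a$ with non-trivial eigenvalue, and it is orthogonal to $b^{h/2}y$.

The eigenvalues of $b$ on the plane $Y^a$ have order $4$ if $p=5$, and order $3$ if $p=7$. So an eigenvector $z\in Y^a$ is isotropic. Therefore
$$\Lambda=\langle z,y,by,\dots,b^{h-1}y\rangle$$
is a maximal isotropic subspace, stable under $\Gamma$. Let $X$ be the spinor variety containing $\Lambda$. We have $\dim X=p(p-1)/2=\dim G$.

*The stabilizer of $\Lambda$ is finite.* Let $\mathfrak s$ be its Lie algebra. The fixed space $\mathfrak g^a$ is the diagonal Cartan subalgebra, whose dual is $\mathbb C[b]/(b^{h/2}+1)$. An element of $\mathfrak s^a$ preserves each line $\mathbb C b^jy$. So it is killed by the $b$-translates of the difference of the weights of the two terms of $y$. This difference is $3+b$ if $p=5$, and $2+b+b^2$ if $p=7$. Both are invertible, so $\mathfrak s^a=0$.

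The stabilizer is reductive, because $a$ and $b$ act irreducibly on $E$. An automorphism of finite order of a non-zero semisimple Lie algebra has non-zero fixed vectors. So $\mathfrak s$ is toral, of dimension at most $h/2$. If it were non-zero, it would contain all $h$ non-trivial characters of $a$, since $b$ permutes them transitively. Hence $\mathfrak s=0$, and the orbit of $\Lambda$ is open.

*The boundary rack.* Let $\xi=\pm\exp(\pi i/h)$. The eigenvalues of $b$ on $E$ are the $\xi^{2m}$, with $m\in\frac12+\mathbb Z$ and $|m|<h/2$. Let $\varrho$ be the cocharacter of $G$ with weight $m$ on the corresponding eigenline. Then $\varrho(\exp(2\pi i/h))=b$. The weights of $\varrho$ on $Y$, grouped by eigenspaces of $b$, are
$$p=5:\quad(0,0),\ (2,-2),\ (3,-1,-1),\ (-3,1,1);$$
$$p=7:\quad(0,0),\ (1,1),\ (-1,-1),\ (3,-3),\ (4,-2,-2),\ (-4,2,2).$$

The subspace $\Lambda$ meets each two-dimensional eigenspace in a line. It meets one three-dimensional eigenspace in a line $l$, and the other in the plane $l^\perp$. After inverting $\varrho$ if necessary, $l$ lies in the eigenspace with weights $(3,-1,-1)$, respectively $(4,-2,-2)$.

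The line in the eigenspace with weights $(h/2,-h/2)$ is isotropic, so it is a weight line. Changing the sign of $\xi$ replaces each $m$ by $m\mp h/2$, and this exchanges the weights of these two weight lines. We may therefore suppose that the line has weight $h/2$.

As $\Lambda$ is not fixed by $\varrho$, neither is $l$. So the limit of $l$ at $t=0$ has weight $-1$, respectively $-2$. In both cases the limit of $l^\perp$ has total weight $-2$. The total weight on the limit of $\Lambda$ is thus $2-1-2=-1$, respectively $3-2-2=-1$. Since $-K_X=(\det\Lambda^*)^{\otimes h}$, Lemma 5.1 applies with $e=h$.

It follows that $\mathcal R_X$ contains the class $\mathcal R_0$ of $b^{\pm1}$ in $\Gamma$. The index of $X$ is $2h$. All coroots lie over $\theta=1$, and $\max_i r_1(i)=h/2$. Hence $N(X)=h^2$. Theorem 4.3 now shows that $\mathfrak B(\mathcal R_0)$ vanishes above degree $16$, respectively $36$.

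Finally, $\mathfrak B(\mathcal R_0)$ is non-zero in degree $h^2$ by [12]. Lemma 2.1(3) and Theorem 4.3 then give $\mathcal R_X=\mathcal R_0$. As $\mathcal R_X$ generates $F$, we get $F=\Gamma$. The data of [12] enter only in this last identification.
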